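\documentclass[11pt]{amsart}

\usepackage{amssymb,amsfonts}
\usepackage{geometry}
\usepackage[colorlinks,linktocpage]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{corB}{Corollary B}
\newtheorem*{thmC}{Theorem C}

\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newtheorem{rems}[thm]{Remarks}

\newcommand{\Ric}{\mathrm{Ric}}
\newcommand{\Sym}{\mathrm{Sym}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\inj}{\operatorname{inj}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fb}{\mathfrak{b}}

\makeatletter
\let\c@equation\c@thm
\makeatother
\numberwithin{equation}{section}

\title[]{Nonnegative Ricci curvature, nilpotency,\\ and Milnor's dimension bound}
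\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Milnor proved that a finitely generated fundamental group of a complete $n$-manifold with $\Ric\ge 0$ has growth degree at most $n$. We show that this inequality is optimal up to a universal factor in every nilpotency step: a free nilpotent group of any step, of sufficiently large rank and of growth degree $D$, is the fundamental group of an open manifold with $\Ric>0$ and dimension at most $CD$. We also show that nilpotency does not force collapse. Every finitely generated virtually nilpotent group is the fundamental group of an open manifold with $\Ric>0$, bounded sectional curvature, and injectivity radius bounded away from zero.
\end{abstract}

\maketitle

\tableofcontents

\parskip=5pt plus 1pt

\section{Introduction}

A closed manifold with $\Ric\ge0$ has a virtually abelian fundamental group \cite{CG}. For open (complete and non-compact) manifolds, the finitely generated groups that occur are exactly the virtually nilpotent ones, by the work of Milnor \cite{Mil}, Gromov \cite{Gro}, Wei \cite{Wei}, and Wilking \cite{Wilk}. In Wei's examples, non-abelian nilpotency has two visible costs: the dimension is large, and the manifold collapses at infinity. This paper studies to what extent these costs are necessary.

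We first recall what is known about the dimension. Let $\Gamma$ be a finitely generated torsion-free nilpotent group of step $s$, and let $k_1,\dots,k_s$ be the ranks of its lower central quotients. Its growth degree is $D(\Gamma)=\sum_j jk_j$ \cite{Bass,Guiv}. We write $n(\Gamma)$ for the least dimension of a complete manifold with $\Ric\ge 0$ and fundamental group $\Gamma$. Milnor's theorem states that
\begin{equation}\label{eq_milnor}
n(\Gamma)\ge D(\Gamma),
\end{equation}
and Anderson \cite{And} improved it by an additive constant for open manifolds. The construction of Wei and of Belegradek--Wei \cite{Wei,BW} is far from this bound. It spends at least $(2j-1)^2$ dimensions on each generator of weight $j$ (see Section \ref{sec_motiv}), whereas \eqref{eq_milnor} asks for only $j$.

Recent results point to the quadratic cost. Pan \cite{Pan} proved that, when the escape rate is not $1/2$, step $s$ forces an $\R$-orbit of Hausdorff dimension at least $s$ in some asymptotic cone of the universal cover. From this, Navarro--Pan--Zhu \cite{NPZ} derived
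\begin{equation}\label{eq_npz}
n\ge 4s(s-1)+\textstyle\sum_j k_j+1
\end{equation}
for manifolds with sublinear diameter growth. This is the cost $(2s-1)^2$ for one generator of top weight. One may therefore expect that every generator has a quadratic cost, so that \eqref{eq_milnor} loses a factor of order $s$ for free nilpotent groups. Our first result shows that this is not the case.

We call $\Gamma$ \textit{graded} if its rational Mal'cev Lie algebra is isomorphic to the graded algebra of its lower central series. Heisenberg groups, free nilpotent groups, and the groups of integral unitriangular matrices are graded.

\begin{thmA}
There are a universal constant $C$ and constants $C(s)$ with the following property. Every graded group $\Gamma$ of step $s\ge2$ is the fundamental group of an open manifold $M$ with $\Ric>0$ and
$$\dim M\le C\cdot s\,k_s+C(s)\cdot(k_1+\dots+k_{s-1}).$$
\end{thmA}

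\begin{corB}
There is a universal constant $C$ such that, for every $s\ge 2$ and every $q\ge q(s)$, the free $s$-step nilpotent group $F_{q,s}$ on $q$ generators satisfies
$$D(F_{q,s})\le n(F_{q,s})\le C\cdot D(F_{q,s}).$$
\end{corB}

We turn to collapse. Virtual abelianness is known under several conditions at infinity, such as small escape rate \cite{Pan_gap} and linear volume growth \cite{NPZ_lin}; see also \cite{Pan_cone,Pan}. Bounded geometry is perhaps the most direct substitute for compactness, and it excludes Wei's non-abelian examples, where a central loop at distance $r$ has length $O(1/r)$. Nevertheless, it places no restriction on a finitely generated fundamental group.

\begin{thmC}
(1) Every finitely generated virtually nilpotent group is the fundamental group of an open manifold with
$$\Ric>0,\qquad |\sec|\le 1,\qquad \inj\ge 1.$$
(2) Let $\Gamma$ be a graded group and let $\eta\in(0,1)$. Then there are an open manifold $(M,p)$ with $\Ric>0$ and $\pi_1(M)\cong\Gamma$, and a constant $A$, such that for all $x\in M$,
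$$|\sec|(x)\le A\,(1+d(p,x))^{-2+2\eta},\qquad \inj(x)\ge A^{-1}(1+d(p,x))^{1-\eta}.$$
\end{thmC}

\begin{rems}
(1) Theorem C(2) fails for $\eta=0$. Indeed, its estimates give $\mathrm{vol}\,B_r(p)\ge cr^{(1-\eta)n}$, so the universal cover has volume growth of order at least $D(\Gamma)+(1-\eta)n$, as in \cite{And}. Hence $\eta n\ge D(\Gamma)$.\\
(2) We have not tried to optimize the universal constant. Theorem A does not decide whether \eqref{eq_npz} holds without sublinear diameter growth, which is asked in \cite{NPZ}. It does not determine $n(\Gamma)$ for the Heisenberg $3$-group either.
\end{rems}

\noindent\textbf{Outline of the proof.} We build the end of $M$ from a family of cross-sections, which are essentially nilmanifolds. Their fundamental groups are much larger than $\Gamma$ and map onto it. Two operations change the topology along the end. The first changes the Euler class of a torus bundle in the direction of a short circle (Lemma \ref{lem_switch}). The second trades an $S^3$ factor for $S^1\times S^2$, with a new non-contractible circle (Lemma \ref{lem_circle}). Each takes place within a bounded range of scales.

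For Theorem C, we tensor the $j$-th layer of $\Gamma$ with the $j$-th symmetric power of a lattice of large rank. The directions that have to shrink are placed irrationally, so that no lattice vector becomes very short. The other directions must grow, which requires positive curvature. We can supply such curvature only to central circles. We therefore repeatedly dismantle a part of the nilmanifold and rebuild it, one central torus at a time (Proposition \ref{prop_regrow}).

For Theorem A, we do this for the layers below the top one. At distance $r$, the Euler class of the top layer then has integer coefficients of size at most $r^{2s}$. A single circle would have to shrink at a rate of order $s$ to carry them, at a cost of order $s^2$ in dimension. We write the coefficients with $5s$ digits instead, and give each digit its own circle. These circles shrink at a bounded rate. As $r$ increases, we square the radix and recycle the circles that become redundant.

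Several ingredients are borrowed. The use of a large warped sphere comes from \cite{Wei,BW}. The model metric in Lemma \ref{lem_switch} is of Sha--Yang type \cite{SY}; see \cite{RT} for surgery on weighted manifolds. Euler classes are changed across monopoles in the Gibbons--Hawking constructions of \cite{HSVZ,BNS_nil}. Lemma \ref{lem_circle} uses slowly varying cross-sections as in \cite{CN}, and creates a cone point by warping as in \cite{HNW}. The insertion of one stage into the next, with a new generator appearing at a large scale, follows Bru\`e--Naber--Semola \cite{BNS}. The passage to finite extensions is due to Wilking \cite{Wilk}.

\section{Preliminaries}

Our constructions depend on a time $t=\log r\ge t_0$, and $t_0$ is always chosen last. The word \textit{bounded} and the symbols $O(\cdot)$ and $o(1)$ refer to $t\to\infty$, with all other data fixed. In contrast, $C(s)$ denotes a constant that depends only on $s$.

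\subsection{Weighted manifolds}

Fix an integer $N\ge2$. A \textit{weighted manifold} is a Riemannian manifold $(X,g)$ with a positive function $h$. We put $\Ric_h=\Ric-Nh^{-1}\nabla^2h$. The Ricci tensor of $g+h^2ds_N^2$ on $X\times S^N$ equals $\Ric_h$ on $TX$ and has no mixed terms. On unit vectors tangent to $S^N$, it equals
\begin{equation}\label{eq_sphere}
(N-1)\big(h^{-2}-|\nabla\log h|^2\big)-h^{-1}\Delta h.
\end{equation}

Consider a multiply warped product $g_U+\sum w_i^2\gamma_i$ with fibers of dimensions $n_i$. We count $h$ among the $w_i$, with multiplicity $N$. Then $\Ric_h$ is block diagonal, with blocks
\begin{equation}\label{eq_warp}
\mathcal R:=\Ric_U-\sum n_iw_i^{-1}\nabla^2w_i\qquad\text{and}\qquad \Ric_{\gamma_i}-(\Delta_\mu\log w_i)\,w_i^2\gamma_i,
\end{equation}
where $\Delta_\mu=\Delta+\sum n_i\langle\nabla\log w_i,\nabla\,\cdot\,\rangle$.

A family of metrics $\sigma_t$ on a closed manifold $\Sigma$ defines a \textit{radial metric} $e^{2t}(dt^2+\sigma_t)$. Given a weight $h(t)$, we set
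$$P=I+\tfrac12\sigma_t^{-1}\dot\sigma_t,\qquad \alpha=\tfrac{d}{dt}\log h,\qquad H=\tr P+N\alpha-1.$$
The radial, tangential, and mixed parts of the endomorphism $e^{2t}\Ric_h$ are respectively
\begin{equation}\label{eq_radial}
\tr(P-P^2-\dot P)+N(\alpha-\alpha^2-\dot\alpha),\qquad \Ric_{\sigma_t}-\dot P-HP,\qquad \operatorname{div}P-d\tr P.
\end{equation}
Unless stated otherwise, lengths on a cross-section are measured by $\sigma_t$.

\subsection{Torus bundles and towers}

By a \textit{$T$-bundle} we mean a principal bundle with connection, whose group is a torus $T$. Such bundles can be added, and they can be pushed forward by homomorphisms of lattices. Given a circle bundle $E$ and a vector $v$ in the lattice of $T$, we write $vE$ for the push-forward by $1\mapsto v$.

A metric on the base $B$ and a flat metric $G$ on $T$ define a metric on the total space. If $\Omega$ is the curvature form, then for $Y$ horizontal and $v$ vertical we have \cite[Chapter 9]{Besse}
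\begin{equation}\label{eq_bundle}
\begin{gathered}
\Ric(Y,Y)=\Ric_B(Y,Y)-\tfrac12\textstyle\sum_i|\Omega(Y,e_i)|^2,\\
\Ric(v,v)=\tfrac14\textstyle\sum_{i,j}\langle\Omega(e_i,e_j),v\rangle^2,\qquad
|\Ric(Y,v)|=\tfrac12|\langle\delta\Omega(Y),v\rangle|.
\end{gathered}
\end{equation}
More generally, let $G$ and $h$ be functions on the base. Then $\Ric_h$ differs from its value for the trivial bundle by
\begin{equation}\label{eq_twist}
O\big(|\Omega|^2+|\nabla\Omega|+|\Omega|\,(|G^{-1}dG|+|d\log h|)\big).
\end{equation}

A \textit{tower} is an iterated torus bundle over a product of round spheres, with a constant flat metric on each torus. In a \textit{family of tower metrics}, the radii and the flat metrics depend on $t$, while the connections do not.

For such a family, the mixed term in \eqref{eq_radial} vanishes. Indeed, $\tr P$ is constant on $\Sigma$, and
$$(\operatorname{div}P)(Y)=\operatorname{div}(PY)-\tfrac12\langle P,\mathcal L_Y\sigma_t\rangle.$$
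This is zero when $Y$ generates the action of the last torus. When $Y$ is a horizontal lift, it equals the same expression on the base, so we conclude by induction. For the same reason, \eqref{eq_warp} remains valid when a fiber is a Berger $3$-sphere with its two warping functions.

\subsection{Nilmanifolds associated with a lattice}\label{subsec_nil}

Let $\Gamma$ be graded of step $s\ge1$. Choose a basis in each layer of its Lie algebra. After multiplying these vectors by an integer, we may assume that the structure constants are divisible by all denominators in the Baker--Campbell--Hausdorff formula up to order $s$. Their integer span is a graded Lie ring $\fn=V_1\oplus\dots\oplus V_s$, and the formula makes it a group $\Gamma_0$. A dilation embeds $\Gamma$ in $\Gamma_0$ with finite index.

For a free abelian group $L$ of finite rank, we define
$$\fn(L)=\bigoplus_{j=1}^sV_j\otimes\Sym^jL,\qquad [v\otimes a,w\otimes b]=[v,w]\otimes ab.$$
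This is a lattice in the nilpotent Lie group $\fn(L)\otimes\R$. We denote the quotient nilmanifold by $Q(L)$. It is functorial in $L$, and $\pi_1(Q(\Z))=\Gamma_0$.

An inner product $G$ on $L\otimes\R$ induces one on each symmetric power, viewed as a quotient of the tensor power. It satisfies $|ab|\le|a||b|$. We declare the chosen basis of $\fn$ orthonormal, and we multiply lengths in the $j$-th layer of $\fn(L)$ by $\kappa^{j-1}$. This gives a left-invariant metric $\sigma(G,\kappa)$ on $Q(L)$. Its Lie bracket has norm $O(\kappa)$, uniformly in $G$. The layers make $Q(L)$ a tower over a point.

Let $y\in L$ be primitive, and put $I_j=y\cdot\Sym^{j-1}L$. Let $Q_j$ be the nilmanifold of the quotient of $\fn(L)$ by the ideal $\bigoplus_{l>j}V_l\otimes I_l$. With the quotient metrics, we obtain Riemannian submersions
\begin{equation}\label{eq_tower}
Q(L)=Q_s\to Q_{s-1}\to\dots\to Q_0=Q(L/\Z y).
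\end{equation}
The $j$-th map is a bundle whose fiber is a central torus $T_j$ with lattice $V_j\otimes I_j$. All these nilmanifolds have brackets of norm $O(\kappa)$. This bound on $Q_j$ persists when $T_j$ is scaled down.

\section{Motivating examples}\label{sec_motiv}

This section is not used in the proofs.

At infinity, Wei's metrics are modeled on $dr^2+r^{2\alpha}ds_N^2+g_r$. Here $g_r$ is a left-invariant metric on $Q(\Z)$ whose $j$-th layer has size $r^{p_j}$. One takes $p_1\le0$. To keep the curvature of $g_r$ of order $r^{-2}$, one needs $p_{j+1}\le p_1+p_j-1$. Hence $p_j\le1-j$, and the center collapses.

The radial Ricci curvature is $r^{-2}\sum(p-p^2)$, where $p$ runs over the exponents of all $n-1$ tangential directions. It is nonnegative exactly when $\sum(2p-1)^2\le n-1$. Thus these models have
$$n\ge1+\sum_j(2j-1)^2k_j.$$
The same computation shows that $s$ directions with bounded exponents cost only $O(s)$ dimensions. This is the saving behind Theorem A.

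Next, consider the quotient of $\R\times\mathbb C^d$ by a screw motion with badly approximable angles. Its generic torus orbit at distance $r$ has one direction of constant size and $d$ directions of size $r$. The first direction is irrational, and the shortest loop of the orbit has length about $r^{d/(d+1)}$. So a direction may stay small while every loop grows. Theorem C rests on the nilmanifolds $Q(L)$ associated with lattices of this kind.

\section{Operations on the end}

\subsection{Admissible families}

We fix $\alpha\in(0,1)$ and a number $\fb\ge1$, which we call the \textit{budget}. We put
$$N=\lceil 3\fb/(\alpha-\alpha^2)\rceil,\qquad K=4N^2,\qquad c_0=(2K)^{-1/2},\qquad h=e^{\alpha t}.$$

\begin{defn}\label{def_adm}
A family of tower metrics is \textit{admissible} if the following hold.\\
(1) $\tr(I+P^2)\le\fb$, and the $t$-derivatives of $P$ of each positive order are $o(1)$.\\
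(2) There is a $P$-invariant orthogonal splitting $T\Sigma=\mathcal E_+\oplus\mathcal E_-$ such that $P\le-1$ on $\mathcal E_-$ and $\Ric_{\sigma_t}\ge K\sigma_t|_{\mathcal E_+}-o(1)\sigma_t$.
\end{defn}

\begin{lem}\label{lem_adm}
The radial metric of an admissible family has $\Ric_h\ge\frac12e^{-2t}$ for large $t$.
\end{lem}

\begin{proof}
We have $|\tr P|\le\fb/2$, $|P|\le N$, and $1\le H<2N$. The radial term in \eqref{eq_radial} is at least $3\fb/2-o(1)$. The tangential term is at least $1-o(1)$, and the mixed term is zero.
\end{proof}

A family of flat or round metrics is \textit{steady} if its lengths are constant multiples of $e^{-\lambda t}$; then $P=1-\lambda$. We often \textit{interpolate} between two steady families on an interval of length $\ell$ comparable to $t$. To do so, we diagonalize them simultaneously and take convex combinations of the logarithms of the lengths. The coefficient is a rescaling of a fixed monotone cutoff function, with derivative at most $2/\ell$.

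Suppose that the ratios of lengths lie in $[e^{-A\ell},e^{A\ell}]$. Then the interpolation has the following properties:
\begin{itemize}
\item $P$ differs by at most $2A$ from a convex combination of its two steady values;
\item this difference is nonpositive if the second family is the smaller one;
\item the derivatives of $P$ are $O(1/\ell)$.
\end{itemize}
Thus, subject to the budget, we may shrink a torus in $\mathcal E_-$. We may also change the radius of a round factor freely within $(0,c_0]$.

An admissible family is \textit{at rest} if it is a product of round spheres of radius $c_0$ and a nilmanifold with bracket of norm $o(1)$, whose tori are orthogonal products of steady tori with $P\le-1$. Our cross-sections always contain two distinguished round factors, denoted by $S^2_*$ and $S^4$. They are used in Lemmas \ref{lem_switch} and \ref{lem_circle}, respectively.

A compact weighted manifold \textit{joins} two families if it agrees with their radial metrics and weights near its inner and outer boundary components.

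\subsection{Changing the Euler class}

Consider a family of tower metrics on $\cP\times F\times S^2_*$ for $|t-t_*|\le1$. Here $\cP\to B$ is a $T$-bundle. The factor $F$ is a possibly empty product of round and Berger spheres with $\Ric\ge0$, of arbitrary sizes. In this subsection we multiply all lengths in the radial metric by $e^{-t_*}$, and we write $U=[t_*-1,t_*+1]\times B$.

\begin{lem}\label{lem_switch}
There are universal constants $a_0,a_1$ with the following property. Let $E\to B$ be a circle bundle, let $\xi$ be a section of its Hermitian line bundle, and let $v$ be a lattice vector of $T$. Suppose that:\\
(1) the family obtained by replacing $\cP$ with $B\times T$ is admissible;\\
(2) the curvatures of $U$ and $E$, and the section $\xi$, are bounded by $\Lambda$ together with ten covariant derivatives, and $\nabla\xi$ has a right inverse of norm at most $\Lambda$ wherever $|\xi|\le1/\Lambda$;\\
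(3) in the radial metric, $S^2_*$ has a constant radius $4\epsilon$, where $\Lambda^{-2a_0}\le\epsilon\le\Lambda^{-a_0}$;\\
(4) $|v|$ and the $C^1$-norm of the curvature of $\cP$ are at most $\Lambda^{-a_1}$.

If $t_*$ and $\Lambda$ are large, then there is a weighted manifold $W$ with $\Ric_h>0$ that joins the given family to the corresponding family on $(\cP+vE)\times F\times S^2_*$. Moreover:\\
(a) $W=(\pi^*\cP+v\hat E)\times F$, where $\hat E$ is a circle bundle over a manifold $\hat U$, and $\pi:\hat U\to B$ induces an isomorphism on $\pi_1$. If $\xi$ has a zero, then the loop $v$ is contractible in $W$.\\
(b) At the scale $\min\{\epsilon,\inj B\}$, the manifold $\hat U$ has bounded geometry, and $\log h$ and the fiber metrics have bounded first and second derivatives.
\end{lem}

\begin{proof}
\textbf{Step 1: a model.} On $(\R^3-B_1(0))\times S^2$, let $\rho=|x|$ and $u=\rho^{-1/2}$, and consider
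\begin{equation}\label{eq_model}
g_{\R^3}+\frac{u}{1-u}\,d\rho^2+16(1-u)\,ds_2^2.
\end{equation}
We regard $\sqrt{1-u}$ and the last factor as polar coordinates of a point $z$ in the unit ball of $\R^3$. Then $\rho=(1-|z|^2)^{-2}$, and the last two terms equal
$$16\big((1-|z|^2)^{-5}d|z|^2+|z|^2ds_2^2\big).$$
Thus \eqref{eq_model} is smooth after the last factor is collapsed at $\rho=1$.

Let $w=4\sqrt{1-u}$, and differentiate with respect to radial arclength. We have $\rho'=\sqrt{1-u}$, $u'=-\frac12u^3\rho'$, and $w'=u^3$. Hence
$$\frac{\rho''}{\rho}=\frac{\rho'w'}{\rho w}=\frac{u^5}4,\quad \frac{w''}{w}=-\frac{3u^5}8,\quad \frac{1-\rho'^2}{\rho^2}=u^5,\quad \frac{1-w'^2}{w^2}=\frac{1-u^6}{16(1-u)}\ge\frac{3u^5}8.$$
It follows that $\Ric\ge u^5/4$. We also find
$$\Delta u=-\tfrac14u^5(1-u)-\tfrac38u^6\le-\tfrac14u^5,\qquad |\nabla^2u|+|\nabla u|^2=O(u^5).$$

Take the product with a Euclidean space, and multiply the whole metric by $e^{2\nu u}$. For a small $\nu>0$ depending on the dimension, the conformal change formula gives $\Ric\ge cu^5$ in all directions. In the Euclidean directions, the leading term is $-\nu\Delta u$. If we scale this model by $\epsilon$, then
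\begin{equation}\label{eq_modelric}
u=(\epsilon/\rho)^{1/2},\qquad \Ric\ge c\,u\rho^{-2}.
\end{equation}

\textbf{Step 2: drilling.} Let $Z=\{t_*\}\times\xi^{-1}(0)$. It has codimension $3$ in $U$. Let $\rho$ be the distance to $Z$, and let $g$ be the radial metric on $U\times T\times F$. We first assume that $F$ is a point.

For this step, we multiply lengths by $\Lambda^{a}$, where $a$ is a large universal constant, and we rescale $\epsilon$ accordingly. We apply the implicit function theorem to $\xi$ in exponential coordinates. By (2), $Z$ then has a tubular neighborhood of radius $1$. Around each point of $Z$ there are Fermi coordinates of radius $1$, not necessarily injective, in which $g$ and $\log h$ are bounded in $C^3$. Here we normalize $h$ and the linear coordinates on $T$ at the center. By (1), $\Ric_h\ge c\Lambda^{-2a}$.

Let $\rho_0$ be a small constant. Let $u$ be $(\epsilon/\rho)^{1/2}$, multiplied by a cutoff that is $1$ for $\rho\le\rho_0$ and $0$ for $\rho\ge2\rho_0$. We keep $h$, and on $\{\rho\ge\epsilon\}\times S^2_*$ we define
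$$\hat g=e^{2\nu u}\Big(g+\frac{u}{1-u}\,d\rho^2+16\epsilon^2(1-u)\,ds_2^2\Big).$$
As in Step 1, this is smooth after $S^2_*$ is collapsed at $\rho=\epsilon$. It is a metric on a product $\hat U\times T$. We estimate its curvature in three regions.

Where $u\ge1/2$, we rescale by $\epsilon^{-1}$ and use the coordinate $z$. Then $\hat g$ is $O(\epsilon)$-close to the model in $C^2$, and $\log h$ is $O(\epsilon)$-close to a constant. Thus $\Ric_h(\hat g)\ge c\epsilon^{-2}$.

At a point with $u\le1/2$ and $\rho\le\rho_0$, we rescale by $\rho^{-1}$. The $2$-jet $J$ of $(g,\log h)$ is then $O(\rho)$-close to the flat jet $J_0$, and the $2$-jet of $u$ is $O(u)$. Apart from the intrinsic curvature of $S^2_*$, which is the same as in the model, $\Ric_h(\hat g)$ is a smooth function $\mathcal F(J,j^2u)$. Therefore
$$\mathcal F(J,j^2u)-\mathcal F(J,0)=\mathcal F(J_0,j^2u)-\mathcal F(J_0,0)+O(\rho u).$$
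Here $\mathcal F(J_0,0)=0$. By \eqref{eq_modelric}, if $\rho_0$ is small, then after scaling back we have
\begin{equation}\label{eq_gain}
\Ric_h(\hat g)\ge\Ric_h(g)+\tfrac c2\,u\rho^{-2}\hat g
\end{equation}
as bilinear forms, where $\Ric_h(g)$ is extended by zero on $S^2_*$.

Where $\rho\ge\rho_0$, we have $\|u\|_{C^2}=O(\epsilon^{1/2})$. This is negligible compared with $\Lambda^{-2a}$ when $a_0>5a$. The directions along $S^2_*$ have curvature of order $\epsilon^{-2}$.

Now let $F$ be arbitrary. By \eqref{eq_warp}, each of $\Ric_h(g)$ and $\Ric_h(\hat g)$ is the sum of $\Ric_F$ and the expression for a flat fiber with the same warping functions. As a bilinear form, $\Ric_F$ is nonnegative and unchanged by the factor $e^{2\nu u}$. So the three estimates still hold. We return to the original scale, where now $\Ric_h(\hat g)\ge c>0$.

\textbf{Step 3: twisting.} Let $\omega(t)$ be a cutoff that is $1$ near $t_*$ and $0$ near $t_*\pm1$. View $E$ as a line bundle, and consider the Hermitian endomorphism
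$$\begin{pmatrix}t-t_*&\omega\xi\\ \omega\xi^*&t_*-t\end{pmatrix}$$
of $E\oplus\mathbb C$. On $U-Z$, its positive eigenline is a line bundle, which we equip with the projected connection. It is trivial near the inner boundary and equals $E$ near the outer boundary. Let $\hat E$ be its pullback to $\hat U$.

By (2) and (3), the eigenvalue gap on $\{\rho\ge\epsilon\}$ is at least a universal negative power of $\Lambda$. Hence the $C^1$-norm of the curvature of $\hat E$ is at most a universal power of $\Lambda$. The same is true of the derivatives of $\log h$ and of the fiber metrics. We replace $\hat U\times T$ by $\pi^*\cP+v\hat E$, where $\pi$ is the natural projection. By (4) and \eqref{eq_twist}, $\Ric_h$ remains positive if $a_1$ is large enough.

Since $Z$ has codimension $3$, the map $\pi$ induces an isomorphism on $\pi_1$. On a $2$-sphere linking $Z$, the new bundle has Euler class $\pm v$, so $v$ is contractible. This proves (a). Property (b) follows from the local descriptions in Step 2.
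\end{proof}

We refer to Lemma \ref{lem_switch} as a \textit{switch}. A bounded number of consecutive switches takes a bounded time. Before such a sequence we interpolate the radius of $S^2_*$ so that (3) holds throughout, and afterwards we restore it to $c_0$. We will not mention these two interpolations again.

\subsection{Closing the end and creating a circle}

\begin{lem}\label{lem_circle}
Consider a family at rest on $\Sigma'\times S^4$, and let $t$ be large.\\
(1) There is a weighted metric with $\Ric_h>0$ on $\Sigma'\times D^5$ that agrees near the boundary with the radial metric at time $t$.\\
(2) Suppose that $\Sigma'=\Sigma''\times S^3$. Then a weighted manifold $\Sigma''\times W'$ with $\Ric_h>0$ joins the given family at time $t$ to a family at rest on $\Sigma''\times S^1\times S^2\times S^4$ at time $t+O(1)$. The family on $\Sigma''$ is the original one. The length of the new circle is bounded above and below, and its value of $P$ is any prescribed number $\le-1$ allowed by the budget. There is a map $W'\to S^1$ that is constant on the inner boundary and is the projection on the outer boundary.

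In both cases $h$ is comparable to $e^{\alpha t}$, and $\log h$ has bounded derivatives at the scale $e^t$.
\end{lem}

\begin{proof}
\textbf{Step 1: changing the exponents.} Consider families in which $S^4$ has a constant radius $c$ and the weight has a constant exponent $\alpha'$. Suppose that every other sphere or torus block, of dimension $n_i$, has a constant $P=p_i$. We call these parameters \textit{good} if $p_i<0$ on tori, $p_i<2$ on spheres, and
$$\sum n_i(p_i-p_i^2)+N(\alpha'-\alpha'^2)>0,\qquad 0<H<\min\{2N,3c^{-2}\}.$$
By \eqref{eq_radial}, good parameters give $\Ric_h>0$, provided that the other spheres have radii at most $2c_0$ and the nilmanifold has curvature $o(1)$. A family at rest has good parameters.

For fixed $c$, the conditions are open and convex, and they persist when $c$ decreases. So we can pass between any two sets of good parameters, by varying them slowly for a bounded time. This changes all lengths by bounded factors, and the curvature of the nilmanifold remains $o(1)$. If a sphere has $p_i\le1$ at both ends, its radius does not increase. Finally, we can correct any given bounded factors in the lengths and in $h$, by slightly perturbing the exponents of a family at rest for a long but bounded time.

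\textbf{Step 2: a conformal deformation.} Let $U$ be a $5$-manifold. Consider $g_U+w^2\gamma+w_3^2ds_3^2$ with a weight $h$, where $\gamma$ has dimension $n'$ and the last factor may be absent. Let $\mathcal R$ be as in \eqref{eq_warp}, and let $\mathcal S=-(\Delta_\mu\log w)g_U$. Given a function $\phi$ on $U$, we make the substitution
\begin{equation}\label{eq_conf}
(g_U,w,w_3,h)\longmapsto\big(e^{-2\phi}g_U,\ e^{-\phi}w,\ w_3,\ e^{(n'+3)\phi/N}h\big).
\end{equation}
The term $3\nabla^2\phi$ from the conformal change cancels against the terms from the warping functions. Hence both $\mathcal R$ and $\mathcal S$ change by
\begin{equation}\label{eq_confchange}
(\Delta\phi)g_U+O\Big(|d\phi|^2+|d\phi|\sum|d\log w_i|\Big).
\end{equation}

Take the flat $\R^5$ with constant $w$ and $h$, and without the last factor. Choose a smooth radial function $\phi_0$ with $\Delta\phi_0>0$ and with $\phi_0=\log|x|$ for $|x|\ge1$. Let $\phi=\delta\phi_0$. For small $\delta>0$, the substitution gives $\mathcal R,\mathcal S>0$. On $\{|x|\ge1\}$, the result is a radial metric with the good parameters
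$$c=1-\delta,\qquad p_i=-\delta/(1-\delta),\qquad H=3/(1-\delta).$$
On any fixed compact part we obtain $\Ric_h>0$, as soon as $\Ric_\gamma\ge-o(1)$. We take $\Sigma'$ as the fiber and apply Step 1. This proves (1).

\textbf{Step 3: a thin region.} We now take $\Sigma''\times S^1\times S^2$ as the fiber in the space of Step 2. For each $\epsilon\in(0,1)$, there is a rotationally symmetric metric on $S^4$ with $\sec\ge2$ that contains the region
$$\tfrac14\big(d\theta^2+\epsilon^2\cos^2\theta\,ds_3^2\big),\qquad|\theta|\le1.$$
It is obtained by rounding the two tips of a spherical suspension, and it has $\Ric\ge6>H$.

This metric is connected to the round one through metrics with $\Ric>H$. To see this, rescale the two warping functions to a common interval, take their convex combinations, and scale the resulting metrics down. Along the end, we slowly deform the round metric to the thin one, keep it fixed for a while, and slowly return. By \eqref{eq_radial}, positivity is preserved without using the intrinsic curvature of the fiber. We call the resulting space $Y_\epsilon$.

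In the thin region, $Y_\epsilon$ has the form considered in Step 2. Here $U$ is an open subset of $\R_+\times(-1,1)\times S^1\times S^2$, the metric $\gamma$ lives on $\Sigma''$, and $w_3=\frac12\epsilon r\cos\theta$. We normalize the scales so that $r=w=h=1$ at a chosen point $o\in U$. Near $o$, the tensors $g_U$, $\mathcal R$ and $\mathcal S$ are positive and independent of $\epsilon$.

\textbf{Step 4: insertion.} Let $\rho$ be the distance to $o$. We apply \eqref{eq_conf} with $\phi=\delta'\log\rho$, multiplied by a fixed cutoff supported near $o$. Where the cutoff equals $1$, the change \eqref{eq_confchange} is
$$3\delta'\rho^{-2}g_U+O(\delta'^2\rho^{-2}+\delta'\rho^{-1}).$$
Elsewhere it is $O(\delta')$. For small $\delta'$, both tensors therefore remain positive, and they are at least $\delta'\rho^{-2}g_U$ near $o$.

Before the substitution, we may also make $g_U$ Euclidean and the warping functions constant on $B_{\rho_1}(o)$, by a cutoff in $B_{2\rho_1}(o)$. The error is $O(\rho_1^{-1})$, which is absorbed when $\rho_1\ll\delta'$. A punctured neighborhood of $o$ then carries an exact radial metric on $\Sigma''\times S^3\times S^4$. Its parameters are good, with $p_i=0$ on $S^3$ and $p_i<0$ on $\Sigma''$.

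We remove a fixed smaller ball around $o$. On the rest of the modified region, the $S^3$-directions have positive Ricci curvature for all $\epsilon\le\epsilon_0$, by \eqref{eq_warp}.

Now start with the given family. By Step 1, we pass to the parameters just found, and we wait until the radius of $S^3$ corresponds to some $\epsilon\le\epsilon_0$. This $\epsilon$ does not depend on $t$. We attach the modified $Y_\epsilon$, choosing its scale, the metric $\gamma$, and the constant factor in $h$ to match. On its outer end, we wait until all spheres other than $S^4$ have radii at most $c_0$. Then we return to rest by Step 1. The required map is the projection to $S^1$, made constant near $o$ by a homotopy.
\end{proof}

\section{Nilpotency without collapse}\label{sec_noncollapse}

\subsection{A sequence of lattice metrics}

We use the notation of Section \ref{subsec_nil}. Let $d\ge20s$ be an integer, and let $L=\Z^{d+1}$ with basis $x_0,\dots,x_d$. Let $\chi:L\to\Z$ be the coefficient of $x_0$. We choose a badly approximable vector $\vartheta\in\R^d$ (see \cite[Chapter II]{Sch}), so that
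$$\operatorname{dist}(q\vartheta,\Z^d)\ge c|q|^{-1/d}\qquad\text{for all integers }q\ne0.$$
We put $x_*=x_0-\sum_a\vartheta_ax_a$.

For $i\in\Z$, let $t_i=(1+d^{-2})^it_0$. Let $y_i$ be the vector $x_a$ with $1\le a\le d$ and $a\equiv i \pmod d$. We define an inner product $G^i_t$ by declaring $x_*,x_1,\dots,x_d$ orthogonal, with
$$|x_*|=e^{-2t},\qquad |y_{l-1}|=\exp\big(-t_l/d-2(t-t_l)\big)\quad\text{for } i-d<l\le i.$$
Each family $G^i_t$ is steady. The family $G^{i+1}_t$ is obtained from it by lengthening $y_i$. In particular, the two families induce the same metric on $L/\Z y_i$.

On the interval $[t_i,t_{i+1}]$, we write $m=e^{t_i/d}$. Since $t_{i+1}-t_{i+1-d}\le t_i/d$, both families satisfy
\begin{equation}\label{eq_lengths}
|x_*|\ge m^{-3d},\qquad m^{-3}\le|x_a|\le m^{-1/2}\quad(1\le a\le d),\qquad |x_0|=O(m^{-1/2}).
\end{equation}
The point of the next lemma is that its exponent does not depend on $d$.

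\begin{lem}\label{lem_basis}
For each $i\ge0$, there is a basis $b_0=y_i,b_1,\dots,b_d$ of $L$ with $|\chi(b_a)|\le e^{2t_i}$ and the following property. For $G^i_t$ and $G^{i+1}_t$, where $t\in[t_i,t_{i+1}]$, its vectors have length at most $1$ and the dual vectors have length at most $m^{16}$.
\end{lem}

\begin{proof}
We use $G^{i+1}_{t_i}$, which is the largest of these metrics. The others shorten vectors by a factor of at most $m^3$.

Let $v\in L-\{0\}$ and $q=\chi(v)$. If $q=0$, then $|v|\ge m^{-3}$. Otherwise,
$$|v|\ge\max\{|q|m^{-3d},\ cm^{-3}|q|^{-1/d}\}\ge cm^{-6}.$$
Every sublattice of rank two therefore has area at least $cm^{-12}$. Since $|y_i|\le1$, the nonzero vectors of $L/\Z y_i$ have length at least $cm^{-12}$. This quotient is generated by vectors of length $O(m^{-1/2})$. So a reduced basis of it has lengths $O(m^{-1/2})$ and dual lengths $O(m^{12})$.

We lift this basis to vectors whose orthogonal projections to $\R y_i$ have length at most $|y_i|/2$, and we adjoin $y_i$. The same two bounds hold for the resulting basis of $L$. Finally, $|\chi(v)|\le e^{2t_i}|v|$ for all $v$.
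\end{proof}

\subsection{Regrowing one direction}

Let $n_0=\dim Q(L)$. The metrics $\sigma(G^i_t,e^{-t/d})$ define a family at rest on
$$Q(L)\times(S^2)^{n_0}\times S^2_*\times S^4.$$
We denote it by $\sigma^i$. On its $j$-th layer, $P=1-2j-(j-1)/d$.

\begin{prop}\label{prop_regrow}
Suppose that $\fb\ge C(s)d^2n_0$ and that $t_0$ is large. Then for each $i\ge0$, a weighted manifold $W_i$ with $\Ric_h>0$ joins $\sigma^i$ at time $(t_i+t_{i+1})/2$ to $\sigma^{i+1}$ at time $t_{i+1}$. Moreover:\\
(1) the projections of its two boundary components to $Q(L/\Z y_i)$ extend to a map on $W_i$ that induces an isomorphism on $\pi_1$;\\
(2) at the scale $e^tm^{-C(s)}$, the curvature and the first two derivatives of $\log h$ are bounded, and the injectivity radius is bounded below.
\end{prop}

\begin{proof}
Consider \eqref{eq_tower} with $y=y_i$. The basis in Lemma \ref{lem_basis} identifies it with a sequence of nilmanifolds that does not depend on $i$. Under this identification, the metrics induced by $\sigma^i$ and $\sigma^{i+1}$ are left-invariant and lie within a factor $m^{C(s)}$ of fixed ones. They agree on $Q_0$.

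The lattice of $T_j$ has a basis formed from the basis of $V_j$ and the monomials divisible by $b_0$. Its vectors $v$ have length at most $1$. We write the bundle $Q_j\to Q_{j-1}$ as $\sum_vvE_v$. The underlying circle bundles are fixed, and their connections are left-invariant with coefficients at most $m^{C(s)}$.

Put $B_j=Q_{j-1}\times(S^2)^{n_0}\times S^4$. For each $E_v$, we fix a transverse section over $B_j$ with a nonempty zero set. We also fix a transverse section of the Hopf bundle over $S^2$. Let $\mathcal H_a$ be the Hopf bundle of the $a$-th sphere. For all these bundles, condition (2) of Lemma \ref{lem_switch} holds with $\Lambda=m^{C_1}$, where $C_1=C_1(s)$. We fix $C_2=C_2(s)$ much larger than $a_1C_1$.

\textbf{Step 1: dismantling.} We do the following for $j=s,s-1,\dots,1$. The current cross-section is the product of $Q_j$, the flat tori $T_{j+1},\dots,T_s$, and the spheres. By interpolation, we shrink $T_j$ by the factor $m^{-C_2}$. Now condition (4) of Lemma \ref{lem_switch} holds over $B_j$, with $T=T_j\times\dots\times T_s$. We switch by $-vE_v$ for each basis vector $v$. This turns $T_j$ into a product factor.

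At the end, the nilmanifold has become $Q_0\times T_1\times\dots\times T_s$. We interpolate the metric on each $T_j$ to the one induced by $\sigma^{i+1}$, with lengths multiplied by $m^{-C_2-4s}$. By \eqref{eq_lengths}, this shrinks the metric. Thus $P\le-1$ on the tori throughout this step.

\textbf{Step 2: rebuilding.} We do the following for $j=1,\dots,s$. The current cross-section is the product of $Q_{j-1}$ with the metric induced by $\sigma^{i+1}$, the small tori $T_j,\dots,T_s$, and the spheres.

For the metric induced by $\sigma^{i+1}$ at time $t_i$, the torus $T_j$ has diameter $O(m^{-1/2})$, by \eqref{eq_lengths}. We can therefore choose lattice vectors $v_a$, where $1\le a\le\dim T_j$, such that the vectors $m^{1/4}v_a$ are $o(1)$-close to an orthonormal basis for that metric. We proceed as follows.

(i) We switch by all $vE_v$ and all $v_a\mathcal H_a$. This is allowed because $T_j$ is still small. We obtain the bundle $Q_j+\sum v_a\mathcal H_a$ over $B_j$.

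(ii) We shrink the common radius $\varrho$ of the $2$-spheres involved from $c_0$ to $|v_1|$.

(iii) We expand $T_j$ and these spheres together by the factor $m^{C_2+4s}$. Then $T_j$ has the metric induced by $\sigma^{i+1}$.

(iv) We restore $\varrho$ to $c_0$.

(v) We switch by all $-v_a\mathcal H_a$. The nilmanifold factor is now $Q_j$.

We check admissibility in (ii)--(iv) by \eqref{eq_bundle}. The curvature form has a part pulled back from $Q_{j-1}$, which is $o(1)$ in $C^1$. On the $a$-th sphere it has the parallel part $v_a\,d\mathrm{vol}/(4\pi\varrho^2)$. Since $\varrho\ge|v_1|$, the sphere directions have Ricci curvature at least $1/(2\varrho^2)\ge K$. The vertical Ricci curvature is nonnegative, and all other terms are $o(1)$.

In (ii) and (iv), the torus $T_j$ is steady, and we place it in $\mathcal E_-$. In (iii), we have $\varrho=|v_1|\le2m^{-1/4}$. A unit vector $v$ tangent to $T_j$ then satisfies
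$$\Ric(v,v)\ge\frac12\sum_a\frac{\langle v,v_a\rangle^2}{(4\pi\varrho^2)^2}\ge c\varrho^{-2}\ge K,$$
so we may place $T_j$ in $\mathcal E_+$.

In (v), we apply Lemma \ref{lem_switch} with $\Lambda=t_i$. Its condition (2) does not involve the injectivity radius. It holds because $B_j$ has bounded curvature, with all derivatives, and the section is pulled back from a sphere of radius $c_0$. The quantities in condition (4) are $O(m^{-1/4})$, which is less than $t_i^{-a_1}$.

\textbf{Step 3: the remaining assertions.} We have used at most $C(s)$ interpolations and a bounded number of switches. We give each interpolation the duration $t_i/(C(s)d^2)$, so that everything fits in the second half of $[t_i,t_{i+1}]$. Each one changes lengths by a factor of at most $m^{C(s)}=e^{C(s)t_i/d}$. Hence $|P|\le C(s)d$, and the budget is respected. Lemmas \ref{lem_adm} and \ref{lem_switch} give $\Ric_h>0$.

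All radii, all lengths of lattice vectors, and all the numbers $\epsilon$ are at least $m^{-C(s)}$. At a scale $e^tm^{-C(s)}$, each piece is thus a torus bundle over a base of bounded geometry, by Lemma \ref{lem_switch}(b). Its curvature form and its fiber metrics have bounded derivatives, and its fibers have no short loops. So its curvature is bounded and its unit balls have volume bounded below. By \cite{CGT}, its injectivity radius is bounded below. This proves (2).

Every piece projects to $Q_0$, and these projections fit together. By Lemma \ref{lem_switch}(a), the fundamental group of each piece is generated by that of its inner boundary. Hence $\pi_1(Q(L))\to\pi_1(W_i)$ is onto. The switches in Step 1 kill the lattices of $T_s,\dots,T_1$ in turn, because their sections have zeros. These lattices generate the kernel of $\pi_1(Q(L))\to\pi_1(Q_0)$. This proves (1).
\end{proof}

\begin{rem}\label{rem_extra}
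For $d\ge C(s)$, the construction can carry two additional factors, provided that their contributions to $\tr(I+P^2)$ are added to the budget. The first is a torus bundle pulled back from $Q_0$, with $P\le-1$ on its fibers and with curvature of $C^1$-norm at most $e^{-t}$. The second is an admissible family on a product $F$ of round and Berger spheres with $\Ric\ge0$. Both may be undergoing interpolations of their own.

In each switch, we include the first factor in $T$ and treat the second as in Lemma \ref{lem_switch}. Condition (4) continues to hold, since $e^{-t}\le m^{-d}$. The positivity of $\Ric_h$ and the bounds on $\log h$ are unaffected. The projection to $Q_0$ lifts to a projection onto the additional torus bundle.
\end{rem}

\subsection{Proof of Theorem C}

\begin{proof}[Proof of Theorem C(2)]
Let $\alpha=1-\eta$. We choose $d$ so large that $d\eta>C(s)$, where $C(s)$ is the exponent in Proposition \ref{prop_regrow}(2). We then choose $\fb$, which determines $N$, and lastly $t_0$.

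We close the family $\sigma^0$ at time $t_0$ by Lemma \ref{lem_circle}(1). For each $i\ge0$, we attach the radial metric of $\sigma^i$ on the first half of $[t_i,t_{i+1}]$, followed by $W_i$. This gives a complete weighted manifold $X$ with $\Ric_h>0$. Let $M=X\times S^N$, with the warped metric. We have
$$h=e^{(1-\eta)t}=o\big(e^tm^{-C(s)}\big).$$
By Proposition \ref{prop_regrow}(2), the expression \eqref{eq_sphere} is positive, so $\Ric_M>0$. By the same proposition, $|\sec|=O(h^{-2})$ and $\inj\ge ch$.

A point at time $t$ has distance $O(e^t)$ from a base point. Indeed, we can follow the radial lines inwards. If such a line meets the tube in a switch, we move within a normal slice to the inner side of the tube, and then continue. This gives the estimates in the theorem.

By van Kampen's theorem and Proposition \ref{prop_regrow}(1), $\pi_1(M)$ is the quotient of $\fn(L)$ by the kernels of all the maps $\fn(L)\to\fn(L/\Z y_i)$. The vectors $y_i$ generate $\ker\chi$, so $\pi_1(M)=\fn(\Z)=\Gamma_0$. A finite cover has fundamental group $\Gamma$ and satisfies the same estimates.
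\end{proof}

\begin{proof}[Proof of Theorem C(1)]
Let $\Gamma'$ be finitely generated and virtually nilpotent. It has a torsion-free nilpotent normal subgroup $\Gamma$ of finite index $l$, and $\Gamma$ embeds in a group of integral unitriangular matrices \cite{KM}. The latter group is graded. By Theorem C(2), $\Gamma$ therefore acts by isometries on a simply connected open manifold $\widetilde M$ with $\Ric>0$ and bounded geometry. The displacements of its nontrivial elements have a uniform positive lower bound.

Following \cite{Wilk}, we embed $\Gamma'$ in the wreath product $\Gamma\wr(\Gamma'/\Gamma)$, which acts on $\widetilde M^l$. We also embed $\Gamma'/\Gamma$ in some $SU(l')$, where $l'\ge2$, and let it act by translations for a bi-invariant metric. Then $\Gamma'$ acts on $\widetilde M^l\times SU(l')$. Nontrivial elements of $\Gamma$ move the first factor by a definite amount, and the remaining elements do so on the second factor. After scaling, the quotient has the required properties.
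\end{proof}

\section{The dimension bound}

Let $\Gamma$ be graded of step $s\ge2$. We apply Section \ref{sec_noncollapse} to the Lie ring $\fn/V_s$, whose nilmanifolds we denote by $\bar Q(L)$. We take $\alpha=1/2$ and a large $d$ depending only on $s$. This part of the construction then needs a budget of at most $C(s)(k_1+\dots+k_{s-1})$.

During the first half of $[t_i,t_{i+1}]$, the family on $\bar Q(L)$ is at rest. We call this half the \textit{$i$-th pause}. Note that $t_{i+1}\le1.01\,t_i$. It remains to add the top layer.

\subsection{Writing the Euler class in digits}

The map $Q(L)\to\bar Q(L)$ is a torus bundle with lattice $V_s\otimes\Sym^sL$. We equip it with the connection given by the top component of the Maurer--Cartan form, which is natural in $L$.

Let $p=5s$. For a homomorphism $\psi:\Sym^sL\to\Z^{2p}$, let $\cP_\psi\to\bar Q(L)$ be the push-forward of this bundle by $\mathrm{id}\otimes\psi$. If $\psi$ vanishes on $y\cdot\Sym^{s-1}L$, then $\cP_\psi$ is pulled back from $\bar Q(L/\Z y)$.

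Let $e_0,\dots,e_{2p-1}$ be the standard basis of $\Z^{2p}$. Given an integer $R$, the \textit{radix}, we define $\zeta:\Z^{2p}\to\Z$ by $\zeta(e_a)=R^a$. We write $\chi$ also for the induced map $\Sym^sL\to\Z$. If $\zeta\psi=\chi$, then the push-forward of $\cP_\psi$ by $\mathrm{id}\otimes\zeta$ is the pullback of $Q(\Z)\to\bar Q(\Z)$. We thus obtain a map
\begin{equation}\label{eq_phi}
\Phi:\cP_\psi\to Q(\Z).
\end{equation}
The composite $Q(\Z x_0)\to Q(L)\to\cP_\psi$ is a right inverse of $\Phi$.

The construction runs in \textit{stages}. In a stage with radix $R$, we put $\tau=\log R$. The stage lasts from the first pause that starts at or after $\tau$ to the first pause that starts at or after $2\tau$. The next stage has radix $R^2$. We take $t_0$ to be the logarithm of the first radix.

Consider an index $i$ in this stage, and let $b$ be a monomial of degree $s$ in the basis of Lemma \ref{lem_basis}. Then
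$$|\chi(b)|\le e^{2st_i}<R^p.$$
We define $\psi_i$ on these monomials as follows, where all digits carry the sign of $\chi(b)$.
\begin{itemize}
\item If $t_i<1.4\tau$, we expand $\chi(b)=\sum_{a<p}n_aR^a$ in base $R$, and set $\psi_i(b)=\sum n_ae_a$.
\item If $t_i\ge1.4\tau$, we expand $\chi(b)=\sum_{a<p}n_aR^{2a}$ in base $R^2$, and set $\psi_i(b)=\sum n_ae_{2a}$.
\end{itemize}
In both cases, $\zeta\psi_i=\chi$, and $\psi_i$ vanishes on the monomials divisible by $b_0=y_i$.

\subsection{One stage}

We replace $\bar Q(L)$ in the cross-section by $\cP_{\psi_i}$, and we add $pk_s$ further $2$-spheres of radius $c_0$. For each basis vector of $V_s$, the fiber contains one copy of $\R^{2p}/\Z^{2p}$. These copies are mutually orthogonal, and we treat them all simultaneously in the same way.

At the beginning of a stage, the vectors $e_a$ are orthogonal, and they are steady with $P=-19$. For $a<p$, their length is $e^{-20t}$. For $a\ge p$, it lies between $e^{-20t}$ and a constant. The stage consists of the following operations.

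(i) On $[1.1\tau,1.2\tau]$, we shrink all the vectors $e_a$ to length $e^{-20t}$.

(ii) Put $f_a=e_{2a+1}-Re_{2a}$ for $a<p$, and note that $\zeta(f_a)=0$. On $[1.2\tau,1.4\tau]$, we interpolate to the metric in which the basis $\{e_{2a},f_a\}$ is orthogonal with lengths $e^{-20t}$. The two metrics differ by a factor of at most $2R$ in length. So $P$ stays within $12$ of $-19$, and in particular $P\le-1$.

(iii) In the first pause with $t_i\ge1.4\tau$, the bundle is changed to $\cP_{\psi_i}$, as described below. After this change, the circles $f_a$ are product factors. We pair each of them with one of the additional $2$-spheres, and we switch by the Hopf bundle. They become $pk_s$ Berger spheres.

(iv) On $[1.6\tau,1.7\tau]$, we shrink the bases of these Berger spheres until they are round. On $[1.7\tau,1.9\tau]$, we expand the round $3$-spheres to radius $c_0$. By \eqref{eq_bundle}, both operations are admissible. In the first one, the Hopf circles belong to $\mathcal E_-$.

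(v) In the last pause of the stage, we apply Lemma \ref{lem_circle}(2) to each $3$-sphere in turn. This gives back the $2$-spheres, together with $pk_s$ new circles having $P=-19$. We rename $e_{2a}$ as $e_a$, and we call the new circles $e_p,\dots,e_{2p-1}$. This is the initial situation for the radix $R^2$, and the renaming is consistent with $\zeta$ and $\psi_i$.

In addition, at the start of the $i$-th pause, for each $i\ge1$, we change $\cP_{\psi_{i-1}}$ to $\cP_{\psi_i}$. We need one switch for each basis vector $z$ of $V_s$ and each monomial $b$ in the $i$-th basis. Its circle bundle is the corresponding component of $Q(L)\to\bar Q(L)$, and its lattice vector is
$$v=z\otimes(\psi_i-\psi_{i-1})(b)\in V_s\otimes\ker\zeta.$$
As in the proof of Proposition \ref{prop_regrow}, condition (2) of Lemma \ref{lem_switch} holds with $\Lambda=m^{C(s)}$.

We verify condition (4). By Lemma \ref{lem_basis}, the matrix relating two consecutive bases has entries at most $m^{16}$. Neither $\psi_{i-1}$ nor $\psi_i$ involves a new circle before it has been shrunk in (i). Allowing one factor $2R$ for the interpolation in (ii), and using $R\le e^t$, we obtain on $[t_i,t_{i+1}]$
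\begin{equation}\label{eq_tiny}
|\psi_{i-1}(b)|+|\psi_i(b)|\le m^{C(s)}R^2e^{-20t}\le e^{-10t}.
\end{equation}
The curvature forms of the component circle bundles have $C^1$-norm at most $m^{C(s)}$. Since $m\le e^{t/d}$, all the vectors $v$ and the curvatures of all intermediate bundles are at most $e^{-t}\le\Lambda^{-a_1}$, once $d\ge C(s)$. So these switches are allowed, and so are those in (iii).

In the second half of $[t_i,t_{i+1}]$, the top bundle is pulled back from $\bar Q(L/\Z y_i)$. By \eqref{eq_tiny}, its curvature has $C^1$-norm at most $e^{-t}$. We can therefore pass from $\sigma^i$ to $\sigma^{i+1}$ by Remark \ref{rem_extra}, while the interpolations in (i), (ii), and (iv) continue.

\subsection{Proof of Theorem A}

\begin{proof}[Proof of Theorem A]
We start at time $t_0$ with $\cP_{\psi_0}$, where all $e_a$ have length $e^{-20t}$. We close this family by Lemma \ref{lem_circle}(1) and attach all the stages. The result is a complete weighted manifold $X$ with $\Ric_h>0$. The weight is comparable to $e^{t/2}$, and its logarithm has bounded derivatives at the scale $e^tm^{-C(s)}$. For $d>2C(s)$ and large $t_0$, the expression \eqref{eq_sphere} is positive. Hence $M=X\times S^N$ has $\Ric>0$.

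We count dimensions. The top torus and its spheres have total dimension $4pk_s=20sk_s$. Each of their interpolations lasts at least $\tau/10$ and changes lengths by a factor of at most $e^{50\tau}$. So $|P|$ is bounded on these directions by a universal constant. The changes of radius of $S^2_*$ need only a budget $C(s)$. We may thus take an integer
$$\fb\le C\,sk_s+C(s)(k_1+\dots+k_{s-1}),$$
with $C$ universal. The number of switches and of applications of Lemma \ref{lem_circle} in a pause depends on $\Gamma$. It affects only the choice of $t_0$, because each of them takes a bounded time. Since $N=12\fb$, we have $\dim M\le13\fb+1$.

It remains to find $\Gamma$ in $\pi_1(M)$. We claim that the maps \eqref{eq_phi} extend to a continuous map $X\to Q(\Z)$.

On the initial cap and on the radial pieces, this is clear. On the pieces from Remark \ref{rem_extra}, it holds because $\Phi$ factors through the top bundle over $\bar Q(L/\Z y_i)$. Every switch of the top bundle uses a vector in $V_s\otimes\ker\zeta$. By Lemma \ref{lem_switch}(a), it does not change the push-forward by $\mathrm{id}\otimes\zeta$, so $\Phi$ extends across it. After (iii), $\Phi$ does not depend on the $3$-spheres.

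Lastly, consider in (v) the creation of the circle $z\otimes e_a$. We compose the map $W'\to S^1$ of Lemma \ref{lem_circle}(2) with the homomorphism into the central torus of $Q(\Z)$ given by $R^{2a}z$, and we translate $\Phi$ by the result. This is the old map on the inner boundary and the new map on the outer boundary. The claim follows.

On the first cross-section, $\Phi$ has a right inverse. So $\Gamma_0=\pi_1(Q(\Z))$ injects into $\pi_1(M)$. The covering space of $M$ corresponding to $\Gamma\subseteq\Gamma_0$ is the desired manifold.
\end{proof}

\begin{proof}[Proof of Corollary B]
The lower bound is \eqref{eq_milnor}. By Witt's formula, $k_j=(1+o(1))q^j/j$ as $q\to\infty$. Hence $C(s)(k_1+\dots+k_{s-1})\le k_s$ for large $q$. Since $sk_s\le D(F_{q,s})$, the upper bound follows from Theorem A.
\end{proof}

\end{document}
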